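\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Non-uniqueness from smooth data]{On non-uniqueness for supercritical defocusing wave equations with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35L71, 35A02, 35D30, 35B44}
\keywords{Nonlinear wave equation, supercritical growth, weak solutions, non-uniqueness, continuation after blow-up.}

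\maketitle

\section{Introduction}

In \cite{MM}, Majdoub and Masmoudi extended a theorem of Struwe \cite{Str} to defocusing wave equations with arbitrary growth. For smooth compactly supported data, a weak solution which obeys the energy inequality agrees with the classical solution for as long as the latter exists. Classical solutions of some supercritical defocusing equations are now known to blow up, so this theorem does not decide whether smooth data determine a single weak solution. We show that they need not. In every dimension $d\geq7$ we construct smooth compactly supported data with two different weak solutions, both satisfying the energy inequality. The equation is scalar and unforced, its potential is smooth and convex, and its nonlinearity is within a factor $1\pm\eps$ of a pure power.\\

Let us recall some related results. Uniqueness for the energy-critical wave equation is studied in \cite{Pl,MP}. In the supercritical range, the flow is known to lose regularity and uniform continuity \cite{Le,CCT,IMM}. Non-uniqueness holds for supercritical wave maps with singular data \cite{ST,Wi}, and we refer to \cite{QZ} for a recent result on weak solutions of semilinear wave equations. For the Navier--Stokes system, non-uniqueness has been derived from an instability acting at all small scales, with singular data or a singular force \cite{JS,ABC,CP}. As far as we know, no defocusing semilinear wave equation was known to have two weak solutions with the energy inequality and the same smooth data.\\

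The paper is organized as follows. Section 2 contains the statement of the result. In Section 3 we construct the free wave around which our solutions are built. Section 4 treats the solution up to its blow-up time, and Section 5 produces two continuations. A geometric lemma and a standard compactness lemma are proved in the Appendix.

\section{Nonlinear Wave Equations}

We study the equation
\begin{equation}\label{wave}
\partial_t^2u-\Delta u+f(u)=0\quad\mbox{on}\quad[0,\infty)\times\R^d,
\end{equation}
with data
\begin{equation}\label{data}
(u,\partial_tu)(0,\cdot)=(u_0,u_1).
\end{equation}
Here $u$ is real valued, $f=F'$ is smooth, $F(0)=0$ and $sf(s)\geq0$ for all $s$. We write $\Box=\partial_t^2-\Delta$ and $\D u=(\partial_tu,\nabla u)$. The energy is
$$E(u,t)=\int_{\R^d}\Big\{\frac12|\D u(t,x)|^2+F(u(t,x))\Big\}\,dx.$$

\begin{defi}\label{weak}
A function $u$ is a {\it weak} solution of \eqref{wave}-\eqref{data} if $(u,\partial_tu)$ is weakly continuous in time with values in $H^1\times L^2$ and takes the data \eqref{data}, if $f(u)\in L^1_{loc}$ and \eqref{wave} holds in the sense of distributions, and if $E(u,t)\leq E(u,0)$ for all $t\geq0$.
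\end{defi}

Global weak solutions exist for all data of finite energy \cite{Se,Li,Sa}. For $f(u)=|u|^{p-1}u$ with $p\leq\frac{d+2}{d-2}$, the problem is globally well-posed in the energy space \cite{GV,SS}. For larger $p$, Tao \cite{T1} found blow-up for defocusing systems, and Shao, Wei and Zhang \cite{SWZ1} for the complex-valued equation. Real-valued blow-up was recently obtained by Cadiot, Ionescu and Palasek \cite{CIP} for $p=3,5,7$ in dimensions $d\geq9,7,6$ respectively, and by Shao, Wei and Zhang \cite{SWZ2} for $d\geq4$ and large odd $p$. These theorems concern the solution before the singularity. Our main result concerns what happens after it.

\begin{thm}\label{main}
Let $p\geq19$ be an odd integer and let $\eps>0$. There is a strictly increasing function $f\in C^\infty(\R)$ with $f(s)=s^p$ for $|s|\leq1$ and
\begin{equation}\label{close}
|f(s)-s^p|\leq\eps|s|^p,\qquad|f^{(k)}(s)|\leq C_k|s|^{p-k}\qquad(|s|\geq1,\ k\geq1),
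\end{equation}
which has the following property. For every $d\geq7$ there are data $(u_0,u_1)\in\mathcal D(\R^d)^2$ for which \eqref{wave}-\eqref{data} has two distinct global weak solutions $u^+$ and $u^-$.

If $d=7$, the data and both solutions are radial, and the classical solution blows up at a finite time $T$. The solutions $u^\pm$ coincide on $[0,T]$, and they are distinct on $[T,T+\tau]$ for every $\tau>0$.
\end{thm}

\begin{rem}
The weak-strong uniqueness theorem of \cite{MM} applies to this $f$. For $d=7$, uniqueness is thus lost exactly when that theorem stops applying. Theorem \ref{main} also shows that convexity of $F$ and closeness of $f$ to a power, in the sense of \eqref{close}, do not imply uniqueness for smooth data.
\end{rem}

\begin{rem}
We do not treat the exact power $f(s)=s^p$ or the dimensions $d\leq6$. Our function $f$ is not odd, and we do not claim that $u^\pm$ conserve energy.
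\end{rem}

The idea of the proof is to stay close to a discretely self-similar free wave $U$ in $\R^{1+7}$. Such a wave is singular along a light cone, so it does not come from smooth data. We place small bumps of $f$ at levels where a level set of the solution touches the backward cone. Each bump emits a thin incoming wave, which supplies one of the missing scales of $U$. After the blow-up time, $U$ is constant on a sequence of regions that shrink to the singular point. Small steps of $f$ turn each region into a switch which copies the state of the next smaller one. This chain has no first member, so all the switches can be on, or all can be off.

Designing the nonlinearity for a self-similar cascade, and using the focusing of radial waves in high dimension, are ideas of Tao \cite{T1,T2}, who applied them to systems. Amplification from small to large scales underlies \cite{JS,ABC,CP}. Our switch relies on the square-root response at a grazing contact, known from impact oscillators \cite{No}. Lemma \ref{energy} is a variant of the relative energy method of \cite{Str,MM}.

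\section{The Background Wave}

From now on $d=7$, except in the proof of Theorem \ref{main}, and the blow-up time is placed at $t=0$. We put
$$a=\frac2{p-1}\leq\frac19,\qquad ap=a+2.$$
Radial functions are viewed as functions of $z=(t,r)$ which are even in $r\in\R$. We write
$$|z|=|t|+|r|,\qquad y=t-|r|,\qquad v=t+|r|,\qquad L=\partial_t-\partial_r.$$

\subsection*{Radial free waves}
Averaging the plane waves $h(t+x\cdot e)$ over $e\in S^6$ gives the free wave
\begin{equation}\label{W}
\begin{split}
W[h](t,r)&=\frac{15}{16}\int_{-1}^1(1-\mu^2)^2h(t+r\mu)\,d\mu\\
&=\frac{30}{(v-y)^5}\int_y^v(v-s)^2(s-y)^2h(s)\,ds.
\end{split}
\end{equation}
Differentiating the last expression we get, for $r>0$,
\begin{equation}\label{Wbound}
r^j|\D^jW[h]|\leq\frac Cr\int_y^v|h|\,ds\quad(j\leq2),\qquad r^3|\D^3W[h]|\leq C\sup_{[y,v]}|h|.
\end{equation}
Integrating it by parts we get
\begin{equation}\label{V}
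\begin{gathered}
W[\phi^{(5)}]=V_\phi(v,y)+V_\phi(y,v),\\
V_\phi(v,y)=\frac{60\phi''(v)}{(v-y)^3}-\frac{360\phi'(v)}{(v-y)^4}+\frac{720\phi(v)}{(v-y)^5}.
\end{gathered}
\end{equation}
By Kirchhoff's formula, the free wave with smooth radial data $(0,Y)$ at time $0$ is $W[\cS Y]$, where
\begin{equation}\label{S}
\cS Y(r)=\frac1{15}\big(15rY+9r^2\partial_rY+r^3\partial_r^2Y\big),\qquad r\in\R.
\end{equation}
Finally (see \cite{Ra}), the radial solution of $\Box u=Y$ with zero data is $u(z)=\iint K(z,z')Y(z')\,dt'dr'$, where, for $r,r'>0$,
\begin{equation}\label{K}
\begin{gathered}
K(z,z')=\Big(\frac{r'}r\Big)^3\,\frac{3\mu^2-1}4\,\one_{\{y'<y<v'<v\}},\\
\mu=1-\frac{2(y-y')(v-v')}{(v-y)(v'-y')}.
\end{gathered}
\end{equation}
On the support of $K$ we have $|\mu|\leq1$.

\subsection*{Profiles}
Let $\kappa$ be a large number and put $\lambda_n=\kappa^{-n}$. We call {\it profile} a function $h\in C^\infty(\R\setminus\{0\})$ with $h(\kappa s)=\kappa^{-a}h(s)$, and we set $\|h\|=\sup|s|^a(|h|+|sh'|)$. If $h$ is a profile, then $W[h]$ is invariant under the rescalings
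$$u^{(n)}(z)=\lambda_n^au(\lambda_nz),$$
and $|W[h]|+|z||\D W[h]|\leq C|z|^{-a}$.

To $g\in\mathcal D(\R)$ we associate
\begin{equation}\label{b}
b(s)=\int_\R g''(s+\zeta^2)\,d\zeta,\qquad b_n(s)=\lambda_n^{-a}b(s/\lambda_n),\qquad h_g=\sum_{n\in\Z}b_n.
\end{equation}
Since $|b^{(j)}(s)|\leq C_j(1+|s|)^{-5/2-j}$, the function $h_g$ is a profile.

\begin{lem}\label{abel}
For every profile $h$ there is $g\in\mathcal D(\R)$ such that $h_g=h$ on $(0,\infty)$ and $\|h_g-h\|$ is as small as we please.
\end{lem}

\begin{proof}
Using a partition of unity, write $h=\sum_n\lambda_n^{-a}b^\circ(\cdot/\lambda_n)$ with $b^\circ\in\mathcal D(\R\setminus\{0\})$. By Abel's inversion formula, the function
$$g^\circ(s)=\frac2\pi\int_s^\infty(s'-s)^{1/2}b^\circ(s')\,ds'$$
satisfies $\int(g^\circ)''(s+\zeta^2)\,d\zeta=b^\circ(s)$. It vanishes for large $s$, and its $j$-th derivative is $O(|s|^{1/2-j})$ as $s\to-\infty$. Let $g$ be $g^\circ$ smoothly cut off between $-2R$ and $-R$, with $R$ large. Then $b=b^\circ$ on $[-R,\infty)$, while $|b^{(j)}(s)|\leq CR^{3/2}|s|^{-5/2-j}$ for $s\leq-R$. Summing over $n$ gives $\|h_g-h\|\leq CR^{a-1}$.
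\end{proof}

The next lemma describes the wave for negative times. It is proved in the Appendix.

\begin{lem}\label{geom}
If $\kappa$ is large, there is a profile $h^-$, vanishing on $(0,\infty)$, with the following property. For every profile $h$ with $\|h-h^-\|$ small, we have $h>0$ on $(-\infty,0)$, and $U=W[h]$ satisfies:
\begin{itemize}
\item[(i)] $U\geq c|z|^{-a}$ for $t\leq0$.
\item[(ii)] The function $t\mapsto U(t,-t)$ has a nondegenerate local maximum at some $t_*\in(-0.9,-0.8)$. At $z_*=(t_*,-t_*)$ we have $\partial_rU<0$. The value $A=U(z_*)$ is larger than $\sup_{t\leq-2}U$.
\item[(iii)] The set $\Sigma=\{U=A,\ t\leq0\}$ is a compact subset of $\{v<2\}\setminus\{0\}$ on which $\D U\neq0$.
\item[(iv)] At each point of $\Sigma\cap\{v\leq0\}$, either $LU\neq0$, or $r\neq0$ and $L^2U\neq0$. The only point of $\Sigma\cap\{v\leq0,\ r\geq0\}$ where $LU=0$ is $z_*$.
\end{itemize}
\end{lem}

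\subsection*{Choice of the wave}
We fix $\kappa$ as in Lemma \ref{geom}, with $\kappa^a\geq10$. For small $\ell>0$, let
$$I=[1-\ell,1+\ell],\qquad J=[2\kappa-\ell,2\kappa+\ell],$$
and define, in $\{r\geq0\}$,
$$P=\{y\in I,\ v\in J\},\qquad\Delta_I=\{y,v\in I\},\qquad\Delta_J=\{y,v\in J\}.$$
The square $P$ has area $2\ell^2$, and its center lies at time $t_0=\kappa+\frac12$. For the centers of $P$ and $\lambda_1P$, formula \eqref{K} gives $\mu=1-4(\kappa-1)^2/(2\kappa-1)^2$, which is close to $0$. Hence there is $c_1>0$, depending only on $\kappa$, such that for small $\ell$
\begin{equation}\label{Ksign}
c_1\leq-\kappa^aK\leq2c_1\ \mbox{ on }P\times\lambda_1P,\qquad0\leq K\leq1\ \mbox{ on }P\times P.
\end{equation}
We may assume that $\eps$ is small, and in particular that $\eps\leq1/72$ and $c_1\eps\leq1/2$. Put
$$\delta=(c_1\eps\ell)^2/8.$$
Since $\iint_{\Delta_I}|K(z,z')|\,dt'dr'\leq C\ell^5$ for $z\in P$, we can fix $\ell$ so small that
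\begin{equation}\label{triangle}
\eps\iint_{\Delta_I}|K(z,z')|\,dt'dr'\leq\delta/4\qquad(z\in P).
\end{equation}

The intervals $\lambda_nI$ and $\lambda_nJ$, $n\in\Z$, are disjoint. Choose $\phi\in C^\infty(0,\infty)$ with $\phi(\kappa s)=\kappa^{5-a}\phi(s)$ and $\phi=-s^5/120$ on $I\cup J$. On each gap between the intervals we take $\phi$ real analytic, by interpolating the two adjacent polynomials with an analytic transition function. These two polynomials are different, so $\phi^{(5)}$ is not constant on any gap. By Lemma \ref{abel}, we can fix a small $B>0$ and $g_0\in\mathcal D(\R)$ such that $h=h_{g_0}$ satisfies Lemma \ref{geom} and $h=B\phi^{(5)}$ on $(0,\infty)$. Our background wave is
$$U=W[h].$$

By \eqref{V}, $U=-B$ on $P\cup\Delta_I\cup\Delta_J$. Conversely, at almost every point of $\{U=-B\}$ all the derivatives of $U$ vanish. Differentiating $(v-y)^5(U+B)$ three times in $v$ or in $y$, we see from \eqref{W} that $h(y)=h(v)=-B$ at such a point. Outside $I\cup J$ the equation $h=-B$ has only countably many solutions. Hence, up to null sets,
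\begin{equation}\label{plateau}
\{U=-B\lambda_n^{-a}\}=\lambda_n(P\cup\Delta_I\cup\Delta_J),\qquad n\in\Z.
\end{equation}

\subsection*{A first-order correction}
Let $\chi(s)=\chi_0(s/B)$, where $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[-3/2,\infty)$ and to $0$ on $(-\infty,-2]$. Define
$$\bar f(s)=s^p\Big(1+\eps\sum_{n\in\Z}\one_{\{\lambda_n^as<-B\}}\,\chi(\lambda_n^as)\Big)$$
and
$$k(s)=-\int_{-\infty}^0\cS[U^p](t,s-t)\,dt.$$
By \eqref{Wbound}, $|\cS[U^p]|\leq C|z|^{-a-1}$. Hence $|k(s)|\leq C|s|^{-a}$, and $k(\kappa s)=\kappa^{-a}k(s)$.

\begin{lem}\label{ridge}
There is $g_1\in\mathcal D(\R)$ with the following property. Let $h_1=h_{g_1}$, and let $\eta_0$ solve $\Box\eta_0=-\bar f(U)$ for $t>0$, with the data of $W[k+h_1]$ at $t=0$. Then
\begin{equation}\label{ridgeeq}
\big|B^{-p}\eta_0-\tfrac12(t-t_0)^2\big|\leq\delta/4\quad\mbox{on }P.
\end{equation}
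\end{lem}

\begin{proof}
Let $\eta_*$ be the solution corresponding to $h_1=0$. By \eqref{Wbound} and \eqref{K} it is continuous for $r>0$. On $P$ we have $\bar f(U)=-B^p$, so $Y=\frac12B^p(t-t_0)^2-\eta_*$ is a continuous radial free wave there. We have to approximate $Y$ by $W[h_1]$, uniformly on $P$.

Let $y_1$ and $v_1$ be the left endpoints of $I$ and $J$. The function $r^3Y$ solves $\partial_y\partial_v(r^3Y)=-\frac32rY$. By Gronwall's inequality, $Y$ depends continuously in the uniform norm on its restrictions to the sides $y=y_1$ and $v=v_1$. We may therefore assume that these restrictions are smooth.

Solve the second order ordinary differential equation $V_{\phi_J}(v,y_1)=Y|_{y=y_1}$ on $J$. Then solve
$$V_{\phi_I}(y,v_1)=Y|_{v=v_1}-V_{\phi_J}(v_1,y)\quad\mbox{on }I,\qquad\phi_I(y_1)=\phi_I'(y_1)=0.$$
The right-hand side vanishes at $y_1$, so that $\phi_I''(y_1)=0$ too. Extend $\phi_I$ and $\phi_J$ to a smooth function $\phi_1$ on $(0,\infty)$ with $\phi_1(\kappa s)=\kappa^{5-a}\phi_1(s)$. By \eqref{V}, $W[\phi_1^{(5)}]$ agrees with $Y$ on the two sides, and hence on $P$. Lemma \ref{abel} gives $g_1$ with $h_{g_1}=\phi_1^{(5)}$ on $(0,\infty)$.
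\end{proof}

The last parameter is a large integer $N$. We put
$$w=\kappa^{-N},\qquad\sigma=w^{1/4},\qquad\omega=w^{1/2-2a},\qquad g=g_0+\sigma g_1.$$
Since $a\leq1/9$, we have $\omega=o(\sigma)$ as $N\to\infty$. From now on $b$ and $b_n$ are associated to this $g$, so that $\sum b_n=h+\sigma h_1$. Constants may depend on all previous choices, but not on $N$ or on the indices $n,j$ below. The nonlinearity will be close to $\sigma s^p$, and the factor $\sigma$ will be scaled out at the end.

\section{Up to the Blow-up Time}

For $s\geq0$ we define
\begin{equation}\label{fplus}
\begin{gathered}
f(s)=\sigma s^p+\sum_{n\geq0}\lambda_n^{-a-2}\varphi_n(\lambda_n^as),\\
\varphi_n(s)=-\gamma_nw^{3/2-a}\,g\Big(\frac{A_n-s}{\alpha_nw}\Big).
\end{gathered}
\end{equation}
The parameters are chosen as follows. If $u$ is $C^2$-close to $U$ near $z_*$, then $t\mapsto u(t,-t)$ has a unique critical point $\tilde t$ near $t_*$. Evaluating at $(\tilde t,-\tilde t)$, we set
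\begin{equation}\label{Pi}
\alpha=-\partial_ru,\qquad\beta=-\tfrac12L^2u,\qquad\Pi(u)=\big(u,\ \alpha,\ 15|\tilde t|^{-3}\sqrt{\beta/\alpha}\,\big)\in\R^3.
\end{equation}
All the triples $(A_n,\alpha_n,\gamma_n)$ will lie in the closed ball $\mathcal B$ of radius $\sqrt\sigma$ around $\Pi(U)$. We say that $\varphi_n$ is {\it tuned} to a solution $u$ if $(A_n,\alpha_n,\gamma_n)=\Pi(u^{(n)})$.

We solve $\Box u+f(u)=0$ in the cone $\Gamma=\{t\geq-2,\ v\leq2\}$. At $t=-2$ we take the data of the smooth free wave $W[\sum_{n<N}b_n]$. We use the notation
$$[u]=|u|+|r||\D u|+r^2|\D\partial_ru|.$$

\begin{prop}\label{before}
If $N$ is large, the parameters can be chosen in $\mathcal B$ so that $u$ is smooth and positive in $\Gamma\cap\{t<0\}$, with
\begin{equation}\label{near}
[u-U]\leq C\sigma|z|^{-a}.
\end{equation}
Moreover, the Cauchy data of $u$ at $t=0$ are those of $W[H_0]$, where
\begin{equation}\label{trace}
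\int_{-\lambda}^\lambda|H_0-h-\sigma(k+h_1)|\,ds\leq C(\omega+\sigma^2+\sigma\lambda^a)\,\lambda^{1-a},\qquad0<\lambda\leq2.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{S} and Duhamel's formula, the Cauchy data of $u$ at time $t$ are those of $W[H_t]$, where
$$H_t(s)=\sum_{n<N}b_n(s)-\int_{-2}^t\cS[f(u)](t',s-t')\,dt'.$$
This function is defined when $(t,s-t)\in\Gamma$, and all integrals in $s$ are restricted to that range.

We argue by continuity. Let $t_1<0$, let all the parameters be in $\mathcal B$, and assume that
\begin{equation}\label{boot}
\begin{gathered}
[u-U]\leq\sigma|\log\sigma|\,|z|^{-a}\quad\mbox{in }\Gamma\cap\{t\leq t_1\},\\
\varphi_n\mbox{ is tuned whenever }-\tfrac34\lambda_n<t_1.
\end{gathered}
\end{equation}
By Lemma \ref{geom}, $u$ is positive and $\varphi_n(u^{(n)})$ vanishes for $t\leq-2$. Put
\begin{align*}
k_t(s)&=-\int_{-2}^t\cS[u^p](t',s-t')\,dt',\\
G_n(t,s)&=-\int_{-2}^t\cS[\varphi_n(u^{(n)})](t',s-t')\,dt'.
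\end{align*}
Then
\begin{equation}\label{split}
\begin{gathered}
H_t=h+\sigma h_1+\sigma k_t+\sum_{n\geq0}R_n(t,\cdot),\\
R_n(t,s)=\lambda_n^{-a}G_n(t/\lambda_n,s/\lambda_n)-b_{n+N}(s).
\end{gathered}
\end{equation}
Since $[u]\leq C|z|^{-a}$, we have $|\cS[u^p]|\leq C|z|^{-a-1}$, and so
\begin{equation}\label{kt}
|k_t(s)|\leq C(|t|+|s|)^{-a}.
\end{equation}
The terms $G_n$ are controlled by the following lemma, whose proof we postpone.

\begin{lem}\label{layer}
There is $c_0\in(0,1/2)$ such that, under \eqref{boot} and for $t\leq t_1/\lambda_n$:
\begin{itemize}
\item[(a)] $\int|G_n(t,s)|\,ds\leq C\omega$;
\item[(b)] $|G_n(t,s)|\leq C_c\,\omega$ if $s\leq-c<0$ and $s-t\geq-c_0$;
\item[(c)] $|G_n(t,s)|\leq Cw^{-a}$ if $t+|s-t|\leq c_0$;
\item[(d)] $|G_n(t,s)-w^{-a}b(s/w)|\leq C\omega$ if $t>-3/4$ and $|s|\leq c_0$.
\end{itemize}
\end{lem}

Let $\lambda\geq|t|$. If $c_0\lambda_n\geq\lambda$, then (d) gives $|R_n|\leq C\omega\lambda_n^{-a}$ on $[-\lambda,\lambda]$. For the other $n$, (a) and the bound $\|b_{n+N}\|_{L^1}\leq C(w\lambda_n)^{1-a}$ give $\|R_n\|_{L^1}\leq C\omega\lambda_n^{1-a}$. Summing, we get
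\begin{equation}\label{L1}
\sum_n\int_{-\lambda}^\lambda|R_n(t,s)|\,ds\leq C\omega\lambda^{1-a}.
\end{equation}

Next let $|s-t|\leq c_0|t|/2$. If $c_0\lambda_n\geq2|t|$ we use (d) again. If $|t|/2\leq\lambda_n<2|t|/c_0$ we use (b) with $c=c_0/4$. For smaller $\lambda_n$ the term $G_n$ vanishes. In the last two cases, $|b_{n+N}(s)|\leq C(w\lambda_n)^{5/2-a}|t|^{-5/2}$. Therefore
\begin{equation}\label{sup}
\sum_n|R_n(t,s)|\leq C\omega|t|^{-a}.
\end{equation}

We now use \eqref{sup} when $0<r\leq c_0|t|/2$, and \eqref{L1} with $\lambda=|z|$ otherwise. Together with \eqref{split} and \eqref{kt}, this yields
$$\frac1r\int_y^v|H_t-h|\,ds\leq C\sigma|z|^{-a}.$$
The quantity $[u-U]$ involves only the Cauchy data at time $t$. Hence \eqref{Wbound} gives \eqref{near}, which improves \eqref{boot} for large $N$. The same computation gives \eqref{near} at $t=-2$. A smooth solution can be continued as long as it is bounded. Thus $u$ exists and satisfies \eqref{near} up to any time $t_1<0$ for which the tuning condition in \eqref{boot} holds.

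We tune the functions $\varphi_n$ by induction. Suppose that $\varphi_0,\dots,\varphi_{n-1}$ are tuned. They stay tuned when we vary the later parameters, because these have no effect before time $-2\lambda_n$. For every $(A_n,\alpha_n,\gamma_n)\in\mathcal B$, the solution exists and satisfies \eqref{near} up to time $-\frac34\lambda_n$. Up to that time it does not depend on $\varphi_m$ for $m>n$. By \eqref{near} and the equation, $u^{(n)}-U=O(\sigma)$ in $C^2$ near $z_*$. So $(A_n,\alpha_n,\gamma_n)\mapsto\Pi(u^{(n)})$ is a continuous map from $\mathcal B$ to itself. Brouwer's theorem gives a fixed point, which tunes $\varphi_n$.

The solution is now defined for all $t<0$. It is locally bounded, hence smooth, up to $t=0$ away from the origin. By \eqref{near}, $|\cS[u^p]-\cS[U^p]|\leq C\sigma|z|^{-a-1}$. The times $t\leq-2$ contribute $O(1)$ to $k$. Hence $|k_0(s)-k(s)|\leq C(\sigma|s|^{-a}+1)$, and \eqref{trace} follows from \eqref{split} and \eqref{L1} as $t\to0$.
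\end{proof}

\begin{proof}[Proof of Lemma \ref{layer}]
We rescale, and we write $u,\varphi,G$ for $u^{(n)},\varphi_n,G_n$. Let $\mathcal L$ be the set where $u\in\operatorname{supp}\varphi$. By \eqref{boot} and Lemma \ref{geom}(i), $\mathcal L$ lies in a neighborhood of $\Sigma$ that shrinks as $N\to\infty$. Since $\varphi^{(j)}=O(w^{3/2-a-j})$, formula \eqref{S} gives
\begin{equation}\label{source}
\cS[\varphi(u)]=\tfrac1{15}r^3(\partial_ru)^2\varphi''(u)+O(w^{1/2-a})\one_{\mathcal L}.
\end{equation}
The last term contributes $O(\omega)$ to each estimate.

Put $r_0=\sigma|\log\sigma|^2$. On $\mathcal L\cap\{|r|\leq r_0\}$ we have $|r\partial_ru|\leq Cr_0$. The contribution of this set to each estimate is thus at most
$$Cr_0^4w^{-1/2-a}\leq C\omega.$$
Near $\Sigma$ and for $|r|\geq r_0$, the difference $\D u-\D U$ tends to $0$ uniformly as $N\to\infty$. The same holds for the second derivatives at a fixed distance from the axis. On this part of $\mathcal L$, the first term in \eqref{source} is $O(w^{-1/2-a})$, and it remains to measure $\mathcal L$.

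Cover $\Sigma$ by finitely many small squares. By Lemma \ref{geom}(iii), the area of $\mathcal L\cap\{|r|\geq r_0\}$ is $O(w)$, which proves (a). A line $t+r=s$ meets this set in length $O(w)$ within a square where $LU\neq0$, and in length $O(\sqrt w)$ within a square off the axis where $L^2U\neq0$. By (iv), only the first case occurs along the half-lines involved in (b), if $c_0$ is small. Again by (iv), one of the two cases always occurs in $\{v\leq c_0\}$. This proves (b) and (c).

We turn to (d). If $c_0$ is small, the half-lines involved do not meet $\mathcal L$ where $r\leq0$, by (i). By (iv), their contribution outside a small fixed neighborhood of $z_*$ is $O(\omega)$.

Consider times close to $t_*$, in the rescaled variables. The functions $\varphi_m$ with $m>n$ have not yet acted. By (c) for all $m\leq n$, and by \eqref{kt}, the rescaled function $H_t$ is $O(w^{-a})$ where $t+|s-t|\leq c_0$. By \eqref{Wbound} and the equation,
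$$|\D^3u|\leq Cw^{-a}$$
in the part of a neighborhood of $z_*$ where $v\leq c_0$.

Let $\tilde t,\alpha,\beta$ be as in \eqref{Pi}. For $|s|\leq c_0$, the function $t\mapsto u(t,s-t)$ is uniformly concave near $t_*$. Let $m(s)$ be its maximum. Since $\varphi$ is tuned, $\alpha_n=\alpha$ and
$$m(s)=A_n-\alpha s+O(s^2).$$
Define an increasing change of variable $t\mapsto\zeta$ by $u(t,s-t)=m(s)-\beta\zeta^2$. Taylor's formula gives
$$r^3(\partial_ru)^2\,\frac{dt}{d\zeta}=|\tilde t|^3\alpha^2+O\big(w^{-a}(|\zeta|+|s|)\big).$$
Since $g$ has compact support,
$$\int|\varphi''(m(s)-\beta\zeta^2)|\,(|\zeta|+|s|)\,d\zeta\leq Cw^{1/2-a}.$$
The error term therefore contributes $O(\omega)$. The main term of $G$ is
$$\frac{\gamma_n|\tilde t|^3}{15}\,w^{-1/2-a}\int g''\Big(\frac{A_n-m(s)+\beta\zeta^2}{\alpha w}\Big)d\zeta=w^{-a}\,b\Big(\frac{A_n-m(s)}{\alpha w}\Big),$$
by the choice of $\gamma_n$. The argument of $b$ is $(s+O(s^2))/w$. By the decay of $b'$, replacing it with $s/w$ costs $O(w^{1-a})$. This proves (d).
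\end{proof}

\section{Beyond the Blow-up Time}

The values of $f$ on $(-\infty,0)$ have played no role so far. Let $\theta$ be a smooth nondecreasing function with $\theta=0$ on $(-\infty,\delta]$ and $\theta=1$ on $[2\delta,\infty)$. For $s<0$ we define
\begin{equation}\label{fminus}
f(s)=\sigma s^p\Big(1+\eps\sum_{n\geq0}(\theta_n\chi)(\lambda_n^as)\Big),\qquad\theta_n(s)=\theta\Big(\frac{-s-B}{\sigma B^p}\Big).
\end{equation}
The terms of the sum have disjoint supports. For $s<0$, the derivative of $\theta_n$ contributes to $f'$ with a positive sign, and that of $\chi$ contributes $O(\eps\sigma s^{p-1})$. For $s>0$, we have $\varphi_n'=O(w^{1/2-a})=o(\sigma)$. So, for small $\eps$ and large $N$, the function $f$ is smooth and strictly increasing, and $|f(s)-\sigma s^p|\leq\eps\sigma|s|^p$.

For $j\geq0$ we define two Lipschitz approximations $f_j^\pm$ of $f$. We first replace $\theta_j$ in \eqref{fminus} by
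$$\theta_j(s)=\theta\Big(\frac{-s-B\pm\sqrt\sigma}{\sigma B^p}\Big).$$
We then make the function constant on each half-line $|s|\geq\sigma^{-1}\lambda_j^{-a}$. Let $F_j^\pm$ be the primitives vanishing at $0$. The functions $f_j^\pm$ are nondecreasing, they agree with $f$ on intervals that exhaust $\R$, and
\begin{equation}\label{fj}
|f_j^\pm(s)|\leq2\sigma|s|^p,\qquad sf_j^\pm\leq CF_j^\pm,\qquad|f_j^\pm|^{p+1}\leq C\sigma(F_j^\pm)^p.
\end{equation}

Let $u_j^\pm$ be the solution of $\Box u+f_j^\pm(u)=0$ in $\Gamma\cap\{t\geq0\}$ which takes at $t=0$ the data given by Proposition \ref{before}. These data have finite energy, and $u_j^\pm$ is radial. We make no claim about its size near the axis. The following estimate replaces such a bound.

\begin{lem}\label{energy}
Write $u,f,F$ for $u_j^\pm,f_j^\pm,F_j^\pm$, and put
$$\psi=u-U,\qquad F_0=\sigma\Lambda^{p+1}|z|^{-2a-2},\qquad\cH=\{F(u)>F_0\},$$
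where $\Lambda$ is a large constant. Then, for $0\leq t\leq\lambda\leq2$,
\begin{equation}\label{en}
\int_{|x|\leq\lambda-t}\big(|\D\psi|^2+\lambda^{-2}\psi^2+F(u)\one_{\cH}\big)\,dx\leq C\sigma^2\lambda^{5-2a}.
\end{equation}
Moreover, $|f(u)|\leq C\sigma|z|^{-a-2}$ outside $\cH$, and $|\psi|\geq|z|^{-a}$ on $\cH$.
\end{lem}

\begin{proof}
By \eqref{fj}, $|f(u)|\leq C_\Lambda\sigma|z|^{-a-2}$ outside $\cH$, and $|u|\geq c\Lambda|z|^{-a}$ on $\cH$. For large $\Lambda$ it follows that $|\psi|\geq|z|^{-a}$ on $\cH$. Hence
\begin{equation}\label{F0}
F_0\one_{\cH}\leq C_\Lambda\sigma|z|^{-a-2}|\psi|.
\end{equation}
The density $e=\frac12|\D\psi|^2+(F(u)-F_0)_+$ satisfies
$$\partial_te-\operatorname{div}(\partial_t\psi\nabla\psi)=-f(u)\,\partial_t\psi\,\one_{\cH^c}+\big(f(u)\,\partial_tU-\partial_tF_0\big)\one_{\cH}.$$
On $\cH$ we have $|f(u)\partial_tU|\leq C\Lambda^{-1}|z|^{-1}F(u)$, by \eqref{fj}. In view of \eqref{F0}, the right-hand side is at most
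$$C_\Lambda\sigma|z|^{-a-2}\big(|\partial_t\psi|+|z|^{-1}|\psi|\big)+C\Lambda^{-1}|z|^{-1}e.$$

At $t=0$, \eqref{near} gives $|\psi|+r|\D\psi|\leq C\sigma r^{-a}$, and $\cH$ is empty. Put
$$\cE(\lambda)=\sup_t\int_{|x|\leq\lambda-t}e\,dx,\qquad M=\sup_{\lambda\leq2}\lambda^{2a-5}\cE(\lambda).$$
The number $M$ is finite, by the local energy inequalities for $u$ and $U$. We integrate over truncated cones $\{v\leq\lambda\}$, where the lateral flux has the good sign. To treat the term containing $|\psi|$, we use
\begin{equation}\label{psi}
|\psi(t,r)|\leq C\sigma r^{-a}+\int_0^t|\partial_t\psi(t',r)|\,dt'
\end{equation}
and Fubini's theorem. We obtain
$$\cE(\lambda)\leq C_\Lambda\sigma^2\lambda^{5-2a}+C_\Lambda\sigma\lambda^{5/2-a}\cE(\lambda)^{1/2}+C\Lambda^{-1}\sum_{i\geq0}\cE(2^{-i}\lambda).$$
Thus $M\leq C_\Lambda(\sigma^2+\sigma\sqrt M)+C\Lambda^{-1}M$. Fixing $\Lambda$ large, we get $M\leq C\sigma^2$. The remaining terms in \eqref{en} are bounded by means of \eqref{psi} and \eqref{F0}.
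\end{proof}

We record the state of the $n$-th switch by the number
$$\Phi_n(u_j^\pm)=\iint_P\theta_n\big((u_j^\pm)^{(n)}\big)\,dt\,dr,$$
where $\theta_n$ is the function used in $f_j^\pm$. Put $\Phi_*=c_1\eps\ell^2$.

\begin{prop}\label{switch}
There are $N_0$ and $n_0$ such that, for $N\geq N_0$, $j>n\geq n_0$ and $u=u_j^\pm$,
$$\Phi_{n+1}(u)=0\ \Longrightarrow\ \Phi_n(u)=0,\qquad\Phi_{n+1}(u)\geq\Phi_*\ \Longrightarrow\ \Phi_n(u)\geq\Phi_*.$$
\end{prop}

\begin{proof}
Otherwise, one of the two implications fails along a sequence for which $N$ and $n$ tend to infinity. We pass to subsequences without further mention. Put $\eta=\sigma^{-1}(u^{(n)}-U)$. The estimate \eqref{en} is scale invariant, so $\eta$ and $\D\eta$ are bounded in $L^\infty_tL^2_x$ on every bounded subset of $\{t\geq0\}$. As $\eta$ is radial, it converges locally uniformly in $\{r>0\}$ to a limit $\bar\eta$. By \eqref{trace} and \eqref{Wbound}, the data of $\bar\eta$ are those of $W[k+h_1]$.

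We identify the limit of $-\Box\eta=\sigma^{-1}\lambda_n^{a+2}f_j^\pm(u(\lambda_n\cdot))$. On the rescaled set $\cH$, this function is $O(\sigma)$ in $L^1_{loc}$, by \eqref{fj} and \eqref{en}. Outside that set it is bounded by $C|z|^{-a-2}$. Each point with $r>0$ eventually lies outside the set, because $u^{(n)}\to U$. In the rescaled variables, the truncation takes place at a level at least $\sigma^{-1}$, the terms $\varphi_m/\sigma$ tend to zero, and the steps $\theta_m$ become sharp at $-B$. Hence $-\Box\eta\to\bar f(U)$ almost everywhere outside the sets \eqref{plateau}.

On the set \eqref{plateau} with index $m$, the factor $\theta_{n+m}$ converges weakly-$*$ to a function $\vartheta$ with values in $[0,1]$. It follows that $\xi=-B^{-p}\bar\eta$ and $\xi_0=-B^{-p}\eta_0$ have the same data, and that
$$\Box(\xi-\xi_0)=-\eps\sum_{m\in\Z}\lambda_m^{-a-2}\,\vartheta\,\one_{\lambda_m(P\cup\Delta_I\cup\Delta_J)}.$$
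On $P$ the convergence is uniform and $\vartheta=\theta(\xi)$. On $\lambda_1P$ we have
$$\Phi':=\lim\Phi_{n+1}(u)=\kappa^2\iint_{\lambda_1P}\vartheta\,dt\,dr.$$

We evaluate $\xi$ on $P$ by formula \eqref{K}. Because of the condition $y'<y<v'<v$, only the sets $P$, $\lambda_1P$ and $\Delta_I$ contribute. Put $Z=c_1\eps\Phi'$. By \eqref{Ksign}, \eqref{triangle} and \eqref{ridgeeq}, we have on $P$
\begin{equation}\label{xi}
\xi(z)=-\tfrac12(t-t_0)^2+X(z)-\eps\iint_PK(z,z')\,\theta(\xi(z'))\,dt'dr'+Y(z),
\end{equation}
where $Z\leq X\leq2Z$ and $|Y|\leq\delta/2$. The integral is nonnegative.

If $\Phi'=0$, then $\xi\leq\delta/2$ on $P$. By uniform convergence, $\Phi_n(u)=0$ far along the sequence.

Suppose now that $\Phi'\geq\Phi_*$. Then $Z\geq Z_*:=(c_1\eps\ell)^2=8\delta$. By \eqref{xi}, $\theta(\xi)$ vanishes on $P$ unless $|t-t_0|\leq2\sqrt Z$. Let $z\in P$ with $|t-t_0|\leq\sqrt{Z_*}$. The part of the backward cone of $z$ where $t'\geq t_0-2\sqrt Z$ has area at most $9Z$. Hence the third term in \eqref{xi} is at least $-9\eps Z\geq-Z/8$, and
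$$\xi(z)\geq-\tfrac12Z_*+\tfrac78Z-\tfrac12\delta\geq\tfrac52\delta.$$
So $\theta(\xi)=1$ on $P\cap\{|t-t_0|\leq\sqrt{Z_*}\}$. Since $\sqrt{Z_*}\leq\ell/2$, this set has area at least $2\ell\sqrt{Z_*}=2\Phi_*$. Therefore $\Phi_n(u)\geq\Phi_*$ far along the sequence. In both cases we have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N$ and $n_0$ large. By \eqref{en} and radial symmetry, $|(u_j^\pm)^{(j)}+B|\leq C\sigma$ on $P$ for $j\geq n_0$. This is much smaller than the shift $\sqrt\sigma$ in the definition of $\theta_j$. Hence $\Phi_j(u_j^+)=2\ell^2\geq\Phi_*$ and $\Phi_j(u_j^-)=0$. By Proposition \ref{switch} and downward induction,
\begin{equation}\label{onoff}
\Phi_n(u_j^+)\geq\Phi_*,\qquad\Phi_n(u_j^-)=0\qquad(n_0\leq n<j).
\end{equation}

Let $d\geq7$ and write $x=(x',x'')\in\R^7\times\R^{d-7}$. Let $u$ be the solution of Proposition \ref{before}. We view its data at $t=-2$ as functions of $x'$, and we multiply them by a radial function in $\mathcal D(\R^d)$ equal to $1$ for $|x|\leq4$. This gives smooth compactly supported data. Put $\Gamma_d=\{t\geq-2,\ t+|x|\leq2\}$.

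Apply Lemma \ref{compact} below to these data, with the approximations $f_j^+$. We obtain a weak solution $\tilde u$, which we keep on $[-2,0]$. For every $t_1<0$, the function $u$ solves the approximate equations in $\Gamma\cap\{t\leq t_1\}$ when $j$ is large. By finite speed of propagation, $\tilde u(t,x)=u(t,x')$ in $\Gamma_d\cap\{t\leq0\}$.

Now restart from the data of $\tilde u$ at $t=0$, and apply Lemma \ref{compact} twice, with $f_j^+$ and with $f_j^-$. Gluing with $\tilde u$, we get two weak solutions $u^\pm$ on $[-2,\infty)$ with the same smooth data. They satisfy the energy inequality, since
$$E(u^\pm,t)\leq E(\tilde u,0)\leq E(\tilde u,-2)\qquad(t\geq0).$$
In $\Gamma_d\cap\{t\geq0\}$, the approximate solutions are the functions $u_j^\pm(t,x')$. By \eqref{en}, these converge along subsequences, locally uniformly for $x'\neq0$. So \eqref{onoff} passes to the limit, and $u^+$ differs from $u^-$ over $\lambda_nP$ for every $n\geq n_0$.

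If $d=7$, all these functions are radial. Outside $\Gamma$ and for $t<0$ we have $r\geq2$, and there the energy bounds a radial solution pointwise. So the solution is classical on $[-2,0)\times\R^7$. It blows up at $t=0$, by \eqref{near} and Lemma \ref{geom}(i).

Finally, we move the initial time to $0$ and replace $u^\pm(z)$ by $\sigma^{1/(p-1)}\nu^{-a}u^\pm(z/\nu)$, with $\nu$ small. This removes the factor $\sigma$ from the nonlinearity and makes it equal to $s^p$ on $[-1,1]$. The bounds \eqref{close} follow from \eqref{fplus} and \eqref{fminus}.
\end{proof}

\section{Appendix}

We first prove the geometric lemma of Section 3.

\begin{proof}[Proof of Lemma \ref{geom}]
Put $h^-=0$ on $(0,\infty)$ and $h^-(s)=10-(s+1)^2$ on $[-4,-5/\kappa]$. Scaling then prescribes $h^-$ on $[-4/\kappa,-5/\kappa^2]$, where it starts from the value $\kappa^a$ with positive slope. On $[-5/\kappa,-4/\kappa]$ we join the two pieces smoothly, with $1\leq h^-\leq\kappa^a$, and with $(h^-)'>0$ wherever $h^-\geq9.5$. This defines a profile, positive on $(-\infty,0)$. For $\kappa^a\geq10$ we have $h^-\leq1$ on $(-\infty,-4]$ and $h^-\geq10$ on $[-4/\kappa,0)$. We first check (i)--(iv) for $h=h^-$. Property (i) is clear from \eqref{W}.

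Consider the region $\{y\leq-1/2\}$. Let $h^*$ be obtained from $h$ by continuing the parabola on $[-5/\kappa,0]$. Then $h-h^*$ is supported in that interval, and its $L^1$ norm is $O(\kappa^{a-1})$. By \eqref{Wbound}, $U-W[h^*]=O(\kappa^{a-1})$ in $C^2$ in this region. Where $-4\leq y\leq v\leq0$, we have
$$W[h^*]=q:=10-(t+1)^2-r^2/7.$$
Moreover, $h^*\leq10-\min((s+1)^2,9)$ on $\R$. This gives $W[h^*]\leq q$ if $|t+1|+|r|\leq3$. Otherwise it gives $W[h^*]\leq10-1/5$, because $[1/2,1]$ has mass greater than $1/10$ for the measure in \eqref{W}.

The ellipse $\{q=10-1/8\}$ lies in $\{-2\leq y\leq v\leq0,\ t<-1/2\}$. On it, $Lq$ vanishes only at $(-7/8,7/8)$, which is on the cone $v=0$, and at $(-9/8,-7/8)$. We have $L^2q<0$, and $\partial_rq<0$ at the first point. Hence, for large $\kappa$, (ii) holds with $A$ close to $10-1/8$. In our region, $\Sigma$ is close to the ellipse, and $U$ is $C^2$-close to $q$ there. Near $z_*$, the derivative $LU$ vanishes exactly once on each line $t+r=s$, and the critical value is strictly decreasing in $s$. It equals $A$ only for $s=0$. This proves (iii) and (iv) in $\{y\leq-1/2\}$.

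Consider now the region $\{y>-1/2,\ t\leq0\}$. On $(-1/2,0)$, the function $h-A$ changes sign exactly once, with nonzero derivative, and it is negative on $(0,\infty)$. This settles the points on the axis, where $U=h(t)$. For $r>0$, put
$$Q(y,v)=\int_y^v(v-s)^2(s-y)^2(h(s)-A)\,ds,$$
which is a positive multiple of $U-A$. If $Q=\partial_yQ=0$, then $(v-s)^2(s-y)(h-A)$ is orthogonal to the affine functions on $(y,v)$. So $h-A$ changes sign at least twice there, which forces $v>0$. The same holds if $Q=\partial_vQ=0$. This proves (iv). If $Q=\partial_yQ=\partial_vQ=0$, then $(v-s)(s-y)(h-A)$ is orthogonal to the quadratic polynomials. This requires three changes of sign and is impossible, which proves (iii).

A perturbation of $h$ that is small in the norm $\|\cdot\|$ changes $U$ by a small multiple of $|z|^{-a}$. The change is small in $C^1$ on compact sets away from the origin, and in $C^2$ on compact sets away from the axis. Thus (i)--(iv) persist, by compactness and by the above argument near $z_*$.
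\end{proof}

For completeness, we also include the classical compactness argument of \cite{Sa}, in the form used above.

\begin{lem}\label{compact}
Let $f$ be the function defined by \eqref{fplus} and \eqref{fminus}, and let $f_j=f_j^+$ or $f_j=f_j^-$. Let $(u_0,u_1)\in(H^1\cap L^{p+1})(\R^d)\times L^2(\R^d)$ have compact support. Then a subsequence of the solutions $u_j$ of $\Box u_j+f_j(u_j)=0$ with these data converges in $C_{loc}([0,\infty);L^2)$ to a weak solution of \eqref{wave}-\eqref{data}.
\end{lem}

\begin{proof}
Since $f_j$ is Lipschitz, $u_j$ is global, has finite speed of propagation and conserves its energy. By \eqref{fj} and dominated convergence, this energy tends to the energy of the data for $F$. By the theorems of Rellich and Ascoli, a subsequence converges in $C_{loc}([0,\infty);L^2)$, and almost everywhere, to some $u$. By \eqref{fj},
$$\int_{\{|u_j|>R\}}|f_j(u_j)|\,dx\leq C/R.$$
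Vitali's theorem then gives $f_j(u_j)\to f(u)$ in $L^1_{loc}$, so that $u$ solves \eqref{wave}. The equation also shows that $\partial_tu_j$ is equicontinuous in time with values in distributions. Hence $\D u_j(t)\rightharpoonup\D u(t)$ in $L^2$ for every $t$, the limit is weakly continuous, and the data are attained. Weak lower semicontinuity and Fatou's lemma give the energy inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, {\em Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, {\em Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, {\em Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

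\bibitem{CP} M. P. Coiculescu and S. Palasek, {\em Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

\bibitem{GV} J. Ginibre and G. Velo, {\em The global Cauchy problem for the nonlinear Klein--Gordon equation}, Math. Z. 189 (1985), 487--505.

\bibitem{IMM} S. Ibrahim, M. Majdoub and N. Masmoudi, {\em Well- and ill-posedness issues for energy supercritical waves}, Anal. PDE 4 (2011), 341--367.

\bibitem{JS} H. Jia and V. \v{S}ver\'ak, {\em Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.

\bibitem{Le} G. Lebeau, {\em Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques}, Bull. Soc. Math. France 133 (2005), 145--157.

\bibitem{Li} J.-L. Lions, {\em Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, Paris, 1969.

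\bibitem{MM} M. Majdoub and N. Masmoudi, {\em On uniqueness for supercritical nonlinear wave and Schr\"odinger equations}, arXiv:1301.4835.

\bibitem{MP} N. Masmoudi and F. Planchon, {\em On uniqueness for the critical wave equation}, Comm. Partial Differential Equations 31 (2006), 1099--1107.

\bibitem{No} A. B. Nordmark, {\em Non-periodic motion caused by grazing incidence in an impact oscillator}, J. Sound Vibration 145 (1991), 279--297.

\bibitem{Pl} F. Planchon, {\em On uniqueness for semilinear wave equations}, Math. Z. 244 (2003), 587--599.

\bibitem{QZ} P. Qu and M. Zhang, {\em Sharp non-uniqueness of weak solutions to the semilinear wave equation}, arXiv:2609.15442.

\bibitem{Ra} M. A. Rammaha, {\em Finite-time blow-up for nonlinear wave equations in high dimensions}, Comm. Partial Differential Equations 12 (1987), 677--700.

\bibitem{Se} I. E. Segal, {\em The global Cauchy problem for a relativistic scalar field with power interaction}, Bull. Soc. Math. France 91 (1963), 129--135.

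\bibitem{SWZ1} F. Shao, D. Wei and Z. Zhang, {\em On blow-up for the supercritical defocusing nonlinear wave equation}, Forum Math. Pi 13 (2025).

\bibitem{SWZ2} F. Shao, D. Wei and Z. Zhang, {\em On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{SS} J. Shatah and M. Struwe, {\em Well-posedness in the energy space for semilinear wave equations with critical growth}, Int. Math. Res. Not. (1994), no. 7, 303--309.

\bibitem{ST} J. Shatah and A. S. Tahvildar-Zadeh, {\em On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994), 719--754.

\bibitem{Sa} W. A. Strauss, {\em On weak solutions of semi-linear hyperbolic equations}, An. Acad. Brasil. Ci. 42 (1970), 645--651.

\bibitem{Str} M. Struwe, {\em On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations}, Int. Math. Res. Not. (2006), Art. ID 76737.

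\bibitem{T1} T. Tao, {\em Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016), 1999--2030.

\bibitem{T2} T. Tao, {\em Finite time blowup for high dimensional nonlinear wave systems with specific smooth nonlinearity}, Comm. Partial Differential Equations 41 (2016), 1204--1229.

\bibitem{Wi} K. Widmayer, {\em Non-uniqueness of weak solutions to the wave map problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 519--532.

\end{thebibliography}

\end{document}
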